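\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.9cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\sH}{\mathcal H}
\newcommand{\sG}{\mathcal G}
\newcommand{\sK}{\mathcal K}
\newcommand{\sR}{\mathcal R}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Quad}{\operatorname{Quad}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSO}{\mathrm{PSO}}
\newcommand{\PSp}{\mathrm{PSp}}
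\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\HSpin}{\mathrm{HSpin}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\scon}{\mathrm{sc}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\tp}{\mathrm{top}}

\begin{document}
\title[Degree four invariants of simple groups]{Degree four invariants and unramified cohomology of simple algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Unramified cohomology, cohomological invariants, equivariant $K$-theory}
\subjclass[2020]{Primary 14E08, Secondary 11E72, 19L47}
\maketitle

\begin{quote}\emph{Abstract.}
We prove that the field of invariants of a generically free representation of a simple complex algebraic group, not of type $A$, has no unramified cohomology in degree four. We also determine all cohomological invariants of degree four of $E_8$, of the adjoint groups of types $E_6$ and $E_7$, of $\PSp_{4k}$ and $\PSO_{4k}$, and of the half-spin groups of rank at least eight. The proofs rest on a computation in the representation ring, filtered by means of the $K$-theory of the Borel construction. As an application, we show that $\CH^3(BE_8)=0$.
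\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a simple (that is, almost simple) algebraic group over $\C$ and let $V$ be a generically free representation of $G$. Noether's problem for $G$ asks whether the field $\C(V)^G$ is stably rational. The answer does not depend on $V$, and it is unknown for many groups, including $E_8$ (cf. \cite{Mer17}). The standard obstructions to stable rationality are the unramified cohomology groups $H^d_{\nr}(\C(V)^G,\Q/\Z)$. The first task is therefore to compute them.

Bogomolov \cite{Bog} showed that these groups vanish for $d=2$. The case $d=3$ was treated in a series of papers by Saltman \cite{Sal}, Merkurjev \cite{Mer02}, \cite{Mer16b}, Garibaldi \cite{Gar06} and Baek \cite{Baek}. The general method is to find the group $\Inv^3(G)$ of all degree three cohomological invariants of $G$-torsors (cf. \cite{GMS}, \cite{Mer16a}) and then to show that its nonzero elements are ramified. No comparable description of $\Inv^4(G)$ has been available. In this paper, we settle the case $d=4$ for all simple groups which are not of type $A$.

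\subsection{Unramified cohomology of classifying spaces}
Our first result is the following.

\begin{thm}\label{thm:A}
Let $G$ be a simple algebraic group over $\C$ which is not of type $A$, and let $V$ be a generically free representation of $G$. Then
\[
H^4_{\nr}(\C(V)^G,\Q/\Z)=0.
\]
\end{thm}

There is no restriction on the isogeny type or on the rank of $G$. The theorem thus covers $E_8$, the half-spin groups, and the groups $\PSp_{2n}$ and $\PSO_{2n}$ attached to central simple algebras with involution.

\subsection{Invariants of degree four}
In the main cases, we deduce Theorem~\ref{thm:A} from a complete list of invariants. Let $F\supset\C$ be a field. If $\alpha=\sum_i(a_i,b_i)\in H^2(F,\Z/2)$, then its divided square
\[
\gamma_2(\alpha)=\sum_{i<j}(a_i,b_i,a_j,b_j)\in H^4(F,\Z/2)
\]
depends only on $\alpha$ (cf. \cite{Vial}). A torsor under $\PSp_{4k}$, $\PSO_{4k}$ or $\HSpin_{4k}$ has an underlying central simple algebra $A$ of degree $4k$. For $\PSO_{4k}$, we also have the two components $C_\pm$ of the Clifford algebra (cf. \cite{KMRT}). For $\HSpin_{16}$, twisting the half-spin representation gives a quadratic form $S$ of dimension $128$.

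\begin{thm}\label{thm:B}
With $\Q/\Z$-coefficients, we have the following.
\begin{enumerate}
\item $\Inv^4(G)=0$ if $G$ is $E_6^{\ad}$, $E_7^{\ad}$, $E_8$, or $\HSpin_{4k}$ with $k\ge5$ odd.
\item $\Inv^4(G)\cong\Z/2$, generated by $\gamma_2(A)$, if $G$ is $\PSp_{4k}$, or $\HSpin_{4k}$ with $k\ge6$ even.
\item $\Inv^4(\PSO_{4k})\cong(\Z/2)^2$ for $k\ge2$, with basis $\gamma_2(A),\gamma_2(C_+)$.
\item $\Inv^4(\HSpin_{16})\cong(\Z/2)^2$, with basis $\gamma_2(A),e_4(S)$.
\end{enumerate}
\end{thm}

\begin{remk}
The mod $2$ invariants were previously determined in all degrees for $\SO_n$, $G_2$ and $F_4$ \cite{GMS}, for $\Spin_n$ with $n\le12$ by Rost and Garibaldi \cite{Gar09}, and for $\PSp_{2n}$ with $n$ odd by MacDonald \cite{Mac}. Those results use explicit parametrizations of torsors. Our upper bounds come instead from the weight lattice. Theorem~\ref{thm:A} was of course known whenever $\C(V)^G$ is known to be retract rational, for instance for $\Spin_n$ with $n\le14$ \cite{Mer17}.
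\end{remk}

\subsection{Cycles of codimension three}
The filtration by codimension of support on the $K$-theory of the Borel construction induces a filtration of the representation ring $R(G)$, called the Chow filtration in \cite{KM}. Our main computation concerns its third graded piece.

\begin{thm}\label{thm:C}
Let $G$ be one of $G_2$, $F_4$, $E_7^{\ad}$, $E_8$, $\PSp_{4k}$, $\PSO_{4k}$ $(k\ge2)$, $\Spin_{2m+1}$ $(m\ge5)$ and $\HSpin_{4k}$ $(k\ge5)$. Then $\gr^3R(G)=0$ and the cycle class map $\CH^3(BG)\to H^6(BG,\Z)$ is injective. Moreover, $\CH^3(BE_8)=0$.
\end{thm}

\subsection{Future direction}
We do not decide the stable rationality of $\C(V)^G$, and we do not treat the groups $\SL_n/\mu_m$. For most of the latter, the Weyl group does not contain $-1$, so that the reduction of \S~\ref{sec:red} does not apply. It would also be interesting to extend our results to degree five, where one would have to control higher Chow groups of $BG$.

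\subsection{Layout of the paper}
In \S~\ref{sec:Chow}, we review the Chow filtration and use the localization theorem to show that it is preserved by an algebraic form of the Becker--Gottlieb transfer. In \S~\ref{sec:Inv}, we construct a map $\epsilon\colon\Inv^4(G)\to\gr^3R(G)$ and show that its kernel comes from quadratic forms on $\pi_1(G)$. The relation between degree four unramified cohomology and codimension three cycles which we use there was studied for projective varieties by Voisin \cite{Voi} and Ma \cite{Ma}.

In \S~\ref{sec:Gen}, we show that a parallelogram law for weights reduces the relevant quotient of $R(G)$ to one or two generators. For large spin and half-spin groups, the parallelogram law cannot remove the second generator. In \S~\ref{sec:Spin}, we remove it by moving a cycle from $B\Spin_{12}$ to other classifying spaces through their generic gerbes. We deal with three small groups in \S~\ref{sec:Ram} and finish the proofs in \S~\ref{sec:End}.

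\subsection{Notations}
All groups are linear algebraic groups over $\C$ and all fields contain $\C$, so we omit Tate twists. We write $H^d(F)=H^d(F,\Q/\Z)$. By the norm residue theorem, its $m$-torsion is $H^d(F,\Z/m)$. We let $\Inv^d(H)$ be the group of natural transformations $H^1(-,H)\to H^d(-)$.

A good pair for $H$ is a representation $V$ with an invariant open subset $U$ which is an $H$-torsor over a quasi-projective variety. As in \cite{Tot} and \cite{EG}, we write $BH$ for $U/H$ when $V\setminus U$ has large codimension.

For a connected semisimple group $G$, we let $\widetilde G$ be its universal cover, $T$ a maximal torus, $\Lambda$ the character lattice of $T$, and $W$ the Weyl group. We fix an invariant inner product on $\Lambda$ and identify $R(G)$ with $\Z[\Lambda]^W$. The augmentation ideal of $R(G)$ is denoted by $I$. Fundamental weights $\omega_i$ are numbered as in Bourbaki. For simple $G$, the Dynkin index of a representation is the multiple of the generator of $H^4(B\widetilde G,\Z)$ given by $-c_2$. The group $\HSpin_{4k}$ is the image of $\Spin_{4k}$ in the half-spin representation $S$ of highest weight $(\frac12,\dots,\frac12)$, and $C_+$ is the Tits algebra of $S$.

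\section{The Chow filtration on the representation ring}\label{sec:Chow}

In this section, we recall the Chow filtration and give a way to construct elements in it.

\subsection{Review of the filtration}
Let $Y$ be a smooth quasi-projective variety with a linearized action of $H$. Choose a good pair $(V,U)$ with $V\setminus U$ of codimension at least $i$. We let $F^iK_0^H(Y)$ be the inverse image of the $i$-th term of the codimension filtration on $K_0((Y\times U)/H)$. Equivalently, it is the subgroup of $K^H_0(Y)=K^H_0(Y\times V)$ generated by equivariant coherent sheaves whose supports have codimension at least $i$. It is independent of the good pair. We shall use the following standard properties (cf. \cite{KM} and \cite[Ex.~15.1.5, 15.3.6]{Ful}).

\begin{enumerate}
\item[(F1)] The filtration is multiplicative and is preserved by pull-backs in $Y$ and in $H$. If $E$ is an equivariant bundle of rank $r$, then $\lambda_{-1}(E)\in F^r$.
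\item[(F2)] If $Y$ is projective of dimension $d$, then $\chi(Y,-)$ maps $F^{i+d}K_0^H(Y)$ to $F^iR(H)$. Restriction to an invariant open subset is surjective on each $F^i$. The isomorphism $K_0^G(G/H)\cong R(H)$ respects the filtrations.
\item[(F3)] The natural map $\CH^i(BH)\to\gr^iR(H)$ is surjective and its kernel is killed by $(i-1)!$. For $i=2$, its inverse is $-c_2$. Duality acts on $\gr^iR(H)$ by $(-1)^i$.
\end{enumerate}

Since $R(H)$ is a finitely generated ring, each $R(H)/F^i$ is a finitely generated abelian group. Algebraically trivial cycles form a divisible group, so they map to zero in $\gr^iR(H)$.

If $G$ is connected semisimple, then $\CH^1(BG)=0$ and hence $I=F^2R(G)$. We also have
\begin{equation}\label{eq:rat}
\CH^*(BG)_\Q\cong\operatorname{Sym}(\Lambda_\Q)^W\cong H^*(BG,\Q)
\end{equation}
(cf. \cite{EG}). If $G$ is simple and not of type $A$, there is no invariant cubic. It follows that $\gr^3R(G)$ is finite and $\CH^3(BG)$ has finite exponent. If $-1\in W$, then every representation is self-dual, so $\gr^3R(G)$ is killed by $2$.

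\subsection{A transfer map}
Let $G$ be connected semisimple. For a subgroup $Q\subset W$, let $N_Q$ be its inverse image in the normalizer of $T$. For $y\in R(N_Q)$, we put
\[
\Tr_Q(y)=\sum_{w\in W/Q}w(y|_T)\in R(G).
\]
The next result is an algebraic version of the transfer of \cite{BG}.

\begin{prop}\label{prop:transfer}
The map $\Tr_Q$ takes $F^iR(N_Q)$ into $F^iR(G)$.
\end{prop}
\begin{proof}
Choose a smooth projective equivariant compactification $\overline Y$ of $Y=G/N_Q$ whose boundary is a simple normal crossing divisor. Its components $D_j$ are $G$-stable. Let $D_J=\bigcap_{j\in J}D_j$, with $D_\emptyset=\overline Y$. By (F2), an element $y\in F^iR(N_Q)$ extends to $\bar y\in F^iK_0^G(\overline Y)$. By (F1) and (F2),
\[
\rho=\sum_J(-1)^{|J|}\chi\bigl(D_J,\bar y\cdot\lambda_{-1}(\Omega^1_{D_J})\bigr)\in F^iR(G).
\]

We compute $\rho|_T$ by the localization theorem \cite{Nie}. On a component $Z$ of $D_J^T$, the conormal part of $\lambda_{-1}(\Omega^1_{D_J})$ cancels the denominator of the fixed point formula. The remaining factor $\lambda_{-1}(\Omega^1_Z)$ is the class of a zero-cycle whose degree is the topological Euler characteristic $e(Z)$. So $Z$ contributes $e(Z)\bar y_Z$, where $\bar y_Z\in R(T)$ is the fibre of $\bar y$ at any point of $Z$. By inclusion and exclusion, $\rho|_T=\sum_Ze(Z\cap Y)\bar y_Z$, where $Z$ now runs through the components of $\overline Y{}^T$. Since $Y^T=W/Q$, this sum is $\Tr_Q(y)$.
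\end{proof}

For $\lambda\in\Lambda$, let $\theta_\lambda=(1-e^\lambda)(1-e^{-\lambda})$. Suppose that $\lambda,\mu$ are nonzero and $\lambda\ne\pm\mu$. We let $P(\lambda,\mu)\in R(G)$ be the sum of the products $\theta_{\lambda'}\theta_{\mu'}$, taken over all sets $\{\pm\lambda',\pm\mu'\}$ in the $W$-orbit of $\{\pm\lambda,\pm\mu\}$.

\begin{cor}\label{cor:P}
We have $P(\lambda,\mu)\in F^4R(G)$.
\end{cor}
\begin{proof}
Let $Q$ be the stabilizer of $\{\pm\lambda,\pm\mu\}$. Every weight $\nu$ extends to a character of the Levi subgroup whose Weyl group is the stabilizer $W_\nu$, and hence to a character of $N_{Q\cap W_\nu}$. Inducing one such character for each $Q$-orbit, we get a four-dimensional representation $E$ of $N_Q$ with weights $\pm\lambda,\pm\mu$. Then $P(\lambda,\mu)=\Tr_Q(\lambda_{-1}(E))$.
\end{proof}

\section{Invariants via the representation ring}\label{sec:Inv}

The goal of this section is to bound $\Inv^4(G)$ in terms of $\gr^3R(G)$ and $\pi_1(G)$.

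\subsection{The Bloch--Ogus spectral sequence}
For any group $H$ and coefficient group $M$, we have the spectral sequence \cite{BO}
\[
E_2^{p,q}(M)=H^p(BH,\sH^q(M))\Longrightarrow H^{p+q}(BH,M).
\]
It satisfies $E_2^{p,q}=0$ for $p>q$, and $E_2^{p,p}(\Z)$ is $\CH^p(BH)$ modulo algebraic equivalence. A theorem of Totaro \cite[Part~1, App.~C]{GMS} says that $\Inv^d(H)=E_2^{0,d}(\Q/\Z)$.

The sheaves $\sH^q(\Z)$ are torsion-free by \cite[Thm.~3.1]{CTV}. Hence the sequences
\[
0\to\sH^q(\Z)\to\sH^q(\Q)\to\sH^q(\Q/\Z)\to0
\]
are exact, and the canonical truncations which define the three spectral sequences fit into exact triangles. The connecting maps $\delta\colon E_2^{p,q}(\Q/\Z)\to E_2^{p+1,q}(\Z)$ therefore commute with $d_2$ up to sign. We define natural maps
\[
\partial=d_2\delta\colon\Inv^4(H)\to E_2^{3,3}(\Z),\qquad
\epsilon\colon\Inv^4(H)\xrightarrow{\partial}E_2^{3,3}(\Z)\to\gr^3R(H).
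\]
Let $\Inv^4_{\tp}(H)$ be the image of $H^4(BH,\Q/\Z)$ in $\Inv^4(H)$.

\begin{prop}\label{prop:BO}
Let $G$ be connected semisimple.
\begin{enumerate}
\item The map $\CH^2(BG)\to H^4(BG,\Z)$ is injective, and its cokernel is naturally isomorphic to $\Inv^3(G)$.
\item The kernel of $\partial$ is $\Inv^4_{\tp}(G)$. Its image is the kernel of $E_2^{3,3}(\Z)\to H^6(BG,\Z)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $q>0$. A section of $\sH^q(\Q)$ on $U/G$ pulls back to zero on $U$, because $H^0(U,\sH^q)=H^0(V,\sH^q)=0$. It thus dies over a finite extension of $\C(U/G)$, and so it is zero. Hence $E_2^{0,q}(\Q)=E_2^{0,q}(\Z)=0$. Together with \eqref{eq:rat}, this forces
\[
E_2^{1,3}(\Q)=E_2^{1,4}(\Q)=E_2^{2,3}(\Q)=0.
\]
It follows that $\delta\colon\Inv^d(G)\to E_2^{1,d}(\Z)$ is bijective for $d=3,4$ and that $\delta$ is injective on $E_2^{2,3}(\Q/\Z)$.

Item (1) and the description of the image of $\partial$ can now be read off from the integral spectral sequence. The kernel of $\partial=\pm\delta d_2$ is the kernel of $d_2$ on $E_2^{0,4}(\Q/\Z)$. This is $\Inv^4_{\tp}(G)$, since the higher differentials have zero target.
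\end{proof}

Let $\pi=\pi_1(G)$. We have $H_2(BG)=\pi$ and $H_3(BG)=0$. In particular, $H^4(BG,\Z)$ is torsion-free. For simple $G$, item (1) therefore shows that $F^3R(G)$ consists of the elements of rank zero and Dynkin index zero.

\subsection{From Chow groups to $K$-theory}
The map $\CH^3(BG)\to\gr^3R(G)$ may have a kernel. We show that this kernel is seen by singular cohomology.

\begin{prop}\label{prop:kernel}
Let $G$ be simple and not of type $A$. Then the kernel $K$ of $\CH^3(BG)\to\gr^3R(G)$ injects into $H^6(BG,\Z)$, and it is zero if $G$ is simply connected. In particular, there is an exact sequence
\begin{equation}\label{eq:main}
0\to\Inv^4_{\tp}(G)\to\Inv^4(G)\xrightarrow{\epsilon}\gr^3R(G).
\end{equation}
\end{prop}
\begin{proof}
In the Brown--Gersten--Quillen spectral sequence, units are permanent cycles. So $K$ is the image of the differential $d\colon H^1(BG,\sK_2)\to\CH^3(BG)$. As $2K=0$, this map factors through $H^1(BG,\sK_2)/2$. By \cite{Sus}, the latter group embeds naturally into
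\[
H^3(BG,\Z/2)=\operatorname{Hom}(\pi[2],\Z/2).
\]

These remarks also apply to $\PGL_2$. We have $R(\PGL_2)=\Z[\theta_\alpha]$ with $\theta_\alpha\in F^2$, so $\gr^3R(\PGL_2)=0$. Hence the Chern class $c_3$ of the adjoint representation is in the image of $d$. It is nonzero in cohomology, as one sees by restriction to $(\Z/2)^2$. Thus $H^1(B\PGL_2,\sK_2)/2$ has order two and $d$ sends its generator to $c_3$.

Every central involution of $\widetilde G$ is the image of $-1$ under a homomorphism $\SL_2\to\widetilde G$. Indeed, we can use $\Spin_3\subset\Spin_n$, the diagonal $\SL_2\subset\Sp_{2n}$, the principal $\SL_2$ in $E_7$, and, for $\Spin_{4k}$, the action on $\C^2\otimes\C^{2k}$ together with its conjugate by a reflection.

Now let $d(x)\in K$ be nonzero. Then $x$ has nonzero image in $\operatorname{Hom}(\pi[2],\Z/2)$. So there is an embedding $\PGL_2\subset G$ under which $x$ remains nonzero modulo $2$. It follows that $d(x)$ restricts to $c_3$ and has nonzero cycle class. This proves the claims about $K$, and \eqref{eq:main} follows from Proposition~\ref{prop:BO}(2).
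\end{proof}

\subsection{Invariants of topological origin}

\begin{prop}\label{prop:top}
The group $\Inv^4_{\tp}(G)$ is zero if $G$ is simple and simply connected, or if $G$ is $E_6^{\ad}$, $E_7^{\ad}$, or $\HSpin_{4k}$ with $k\ge3$ odd. It is generated by $\gamma_2(A)$ for $\PSp_{4k}$ and $\HSpin_{4k}$, and by $\gamma_2(A)$ and $\gamma_2(C_+)$ for $\PSO_{4k}$ with $k\ge2$.
\end{prop}
\begin{proof}
By \cite{EM}, $H^4(K(\pi,2),\Q/\Z)$ is naturally the group $\Quad(\pi)$ of quadratic forms $\pi\to\Q/\Z$. The fibration $B\widetilde G\to BG\to K(\pi,2)$ gives an exact sequence
\[
0\to\Quad(\pi)\to H^4(BG,\Q/\Z)\to H^4(B\widetilde G,\Q/\Z)=\Q/\Z.
\]
Let $q\in H^4(BG,\Q)$ be the invariant quadratic form on cocharacters with value $1$ on short coroots. It restricts to the generator of $H^4(B\widetilde G,\Z)$. Its rational multiples map onto the last term above, and they give zero invariants since $E_2^{0,4}(\Q)=0$. The reduction of $q$ itself lies in $\Quad(\pi)$. Restriction to $BT$ shows that it is the form $\bar q$ induced by $q$ on $\pi$. We conclude that $\Inv^4_{\tp}(G)$ is a quotient of $\Quad(\pi)/\langle\bar q\rangle$.

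We have $\Quad(\Z/3)=\Z/3$ and $\Quad(\Z/2)=\Z/4$. The value of $\bar q$ on a generator of $\pi$ is $2/3$ for $E_6^{\ad}$, $3/4$ for $E_7^{\ad}$, and $k/4$ for $\HSpin_{4k}$. This proves the first claim.

If $2\pi=0$, then $\Quad(\pi)$ is generated by the Pontryagin squares $\mathfrak P_\chi$ of the characters $\chi$ of $\pi$, where $\mathfrak P_\chi$ is $0$ on $\ker\chi$ and $1/4$ elsewhere. The corresponding invariant is the Pontryagin square of the Tits class $\alpha=\sum_i(a_i,b_i)$ of $\chi$. This is the square of any lift of $\alpha$ to $H^2(F,\Z/4)$. Lifting each symbol, we see that it equals $\gamma_2(\alpha)$ in $H^4(F)$. In particular, $2\Quad(\pi)$ maps to zero.

Finally, for $\PSO_{4k}$, the values of $\bar q$ on the nonzero elements of $\pi$ are $(\frac12,\frac k4,\frac k4)$. Those of $\mathfrak P_A$ are $(0,\frac14,\frac14)$, and those of $\mathfrak P_{C_\pm}$ are $(\frac14,0,\frac14)$ and $(\frac14,\frac14,0)$. We get the relation $\gamma_2(C_+)+\gamma_2(C_-)=(k+1)\gamma_2(A)$, which finishes the proof.
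\end{proof}

\section{Generators of the augmentation ideal}\label{sec:Gen}

In this section, we find small generating sets for $I/F^4R(G)$.

\subsection{The parallelogram law}\label{sec:red}
We assume that $G$ is simple and $-1\in W$. The elements $M_\nu=\sum_{\lambda\in W\nu}(1-e^\lambda)$, for nonzero dominant $\nu\in\Lambda$, form a basis of $I$. Let $\sR\subset I$ be the subgroup generated by $2I$, by $I^2$, and by the elements $P(\lambda,\mu)$ with $\lambda$ in the root lattice. By Corollary~\ref{cor:P},
\begin{equation}\label{eq:R}
\sR\subset2I+F^4R(G).
\end{equation}

A \emph{splitting} of $\nu$ will mean an unordered pair $\{\lambda,\mu\}$ of distinct nonzero elements of $\Lambda$, at least one of them in the root lattice, such that $\lambda+\mu=\nu$ and one of the following holds.
\begin{enumerate}
\item[(i)] $(\lambda,\mu)>0$.
\item[(ii)] Some element of $W$ fixes one member of the pair and negates the other.
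\end{enumerate}
Note that (ii) holds if one member is a root orthogonal to the other.

\begin{lem}\label{lem:red}
Suppose that $\nu$ is a sum of two nonzero dominant elements of $\Lambda$, or that $\nu$ has a $W_\nu$-stable set of splittings of odd cardinality. Then $M_\nu$ is congruent modulo $\sR$ to a combination of the $M_\lambda$ with $|\lambda|<|\nu|$.
\end{lem}
\begin{proof}
If $\nu=\lambda+\mu$ with $\lambda,\mu$ dominant, then $M_\nu+M_\lambda M_\mu$ involves only shorter weights.

In the second case, choose a splitting $\{\lambda,\mu\}$ whose $W_\nu$-orbit has odd cardinality $d$. We have the identity
\[
\theta_\lambda\theta_\mu=2\theta_\lambda+2\theta_\mu-\theta_{\lambda+\mu}-\theta_{\lambda-\mu}.
\]
The weight $\lambda-\mu$ is shorter than $\nu$ in case (i) and conjugate to $\nu$ in case (ii). So, modulo shorter weights, $P(\lambda,\mu)$ equals $-cM_\nu$, where $c$ counts the pairs $\{\lambda',\mu'\}$ with sum $\nu$ for which $\{\pm\lambda',\pm\mu'\}$ is conjugate to $\{\pm\lambda,\pm\mu\}$. Since $-1\in W$, either of (i) and (ii) implies that such a pair is conjugate to $\{\lambda,\mu\}$, necessarily by an element of $W_\nu$. Hence $c=d$ is odd.
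\end{proof}

\begin{prop}\label{prop:gen}
Let $\alpha$ be the dominant short root.
\begin{enumerate}
\item If $G$ is $G_2$, $F_4$, $E_7^{\ad}$, $E_8$, $\PSp_{4k}$ or $\PSO_{4k}$ $(k\ge2)$, then $I=\sR+\Z M_\alpha$.
\item If $G$ is $E_7^{\scon}$, $\Spin_{2m+1}$ or $\HSpin_{4k}$ $(k\ge3)$, then $I=\sR+\Z M_\alpha+\Z M_s$, where $s$ is the minuscule weight in $\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
We use Lemma~\ref{lem:red} and induction on the length. It suffices to give an odd $W_\nu$-stable set of splittings for each indecomposable dominant $\nu\in\Lambda$ other than $\alpha$ and $s$.

\textbf{Case 1:} $G_2$ and $F_4$. The dominant long root of $F_4$ is a sum of two orthogonal short roots in exactly three ways. Each of the other weights to be considered is, in exactly one way, a sum of two roots of equal length at an angle of $60^\circ$.

\textbf{Case 2:} $E_8$. We take the pairs $\{\lambda,\nu-\lambda\}$ with $\lambda\in W_\nu\lambda_0$, as in the following table. Roots have squared length $2$.
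\[
\begin{array}{c|cccccc}
\nu&\omega_1&\omega_3&\omega_4&\omega_5&\omega_6&\omega_7\\ \hline
\lambda_0&\omega_8&\omega_8&\omega_8&\omega_1&\omega_8&\omega_8\\
(\lambda,\nu-\lambda)&0&2&4&4&2&1\\
|W_\nu\lambda_0|&14&7&5&5&3&2\\
\text{number of pairs}&7&7&5&5&3&1
\end{array}
\]
For $\omega_2$, we use the model of $\Lambda$ which consists of the integral vectors with even sum and the half-integral vectors with odd sum. Then $\omega_2$ is conjugate to the primitive vector $\nu=(1,\dots,1)$. The vectors $\lambda$ with $(\lambda,\lambda)=(\lambda,\nu)=4$ are those with four entries $1$ and four entries $0$. They form $35$ splittings, which satisfy (ii) by changes of sign.

\textbf{Case 3:} $E_7$. For $\nu=\omega_3,\omega_4,\omega_6$, we let $\lambda$ run through the orbit $W_\nu\omega_1$ of the highest root. This gives $1,3,5$ splittings, with inner products $1,2,0$ respectively. The remaining weights are $\omega_i$ with $i\in\{2,5\}$ for $E_7^{\scon}$, and $\omega_i+\omega_j$ with $i\le j$ in $\{2,5,7\}$ for $E_7^{\ad}$. Here we let $\lambda$ run through the roots for which $(\lambda,\omega_i)$ is maximal. There are $7$, $5$ or $27$ of them according as $i=2$, $5$ or $7$. In each case, $(\lambda,\nu)\ge2$ and $\nu-\lambda$ is not a root, so these roots give distinct splittings.

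\textbf{Case 4:} $\PSp_{2n}$ and $\PSO_{2n}$, with $n=2k$. The lattice $\Lambda$ consists of the vectors in $\Z^n$ with even sum. Up to the sign of the last entry, the indecomposable dominant weights are of the form $(1^{2j},0^{n-2j})$, or $(2^a,1^b,0^c)$ with $a$ and $c$ odd. For the first kind with $j\ge2$, we divide the support into two nonempty parts of even size. This can be done in $2^{2j-2}-1$ ways. For the second kind with $\nu\ne2e_1$, we take the $a$ pairs $\{2e_i,\nu-2e_i\}$ with $i\le a$. In both cases, (ii) holds by an even number of sign changes. For $\nu=2e_1$, we take the $n-1$ pairs $\{e_1+e_j,e_1-e_j\}$.

\textbf{Case 5:} $\HSpin_{2n}$, with $n=2k$. Apart from $s=\omega_n$ and weights treated in Case~4, we have to consider $\nu=\omega_i+\omega_{n-1}$ with $i\le n-3$ odd. After changing the sign of the last coordinate, $\nu=((\frac32)^i,(\frac12)^{n-i})$. The $i(n-i)$ roots $\lambda=e_j+e_l$ with $j\le i<l$ are orthogonal to $\nu-\lambda$ and give the required splittings.

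\textbf{Case 6:} $\Spin_{2m+1}$. For $\nu=(1^j,0^{m-j})$ with $j\ge2$, we divide the support into two nonempty parts. There are $2^{j-1}-1$ ways to do so.
\end{proof}

\begin{cor}\label{cor:gen}
We have $\gr^3R(G)=0$ whenever $I=2I+F^4R(G)+\Z M_\alpha$, and in particular for the groups in Proposition~\ref{prop:gen}(1). For the groups in Proposition~\ref{prop:gen}(2), $\gr^3R(G)$ has order at most two. It is generated by a primitive integral combination of $M_\alpha$ and $M_s$ of Dynkin index zero.
\end{cor}
\begin{proof}
By \eqref{eq:R} and Nakayama's lemma, the given elements generate $(I/F^4R(G))\otimes\Z_{(2)}$. The group $\gr^3R(G)$ is killed by $2$ and is the kernel of the Dynkin index on $I/F^4R(G)$.
\end{proof}

\subsection{The adjoint group of type $E_6$}

\begin{prop}\label{prop:E6}
For $G=E_6^{\ad}$, we have $\gr^3R(G)\otimes\Z_{(3)}=0$.
\end{prop}
\begin{proof}
We work over $\Z_{(3)}$. By (F3), it suffices to show that duality acts trivially on $R(G)/F^4$.

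The stabilizer of a nonzero weight $\lambda$ contains, with index prime to $3$, the Weyl group $Q$ of a Levi subgroup $L$ of type $A_2^j$, where $j\in\{0,1,2\}$. So the orbit sum of $e^\lambda$ is a unit multiple of $\Tr_Q(e^\lambda)$. The character group $X$ of $L$ is the root lattice of the orthogonal root system $\Psi$, which is of type $E_6$, $A_2\times A_2$ or $A_2$. Let $J$ be the augmentation ideal of $\Z_{(3)}[X]$. By Proposition~\ref{prop:transfer}, $\Tr_Q$ induces a map on coinvariants
\[
(\Z_{(3)}[X]/J^4)_{W(\Psi)}\to(R(G)/F^4)\otimes\Z_{(3)}.
\]
We have to show that it kills the $(-1)$-eigenspace of duality.

The graded pieces of this eigenspace are quotients of the coinvariants of $X$ and $\operatorname{Sym}^3X$. Consider a monomial of degree $1$ or $3$ in the simple roots of $\Psi$. Unless it is $\beta^2\beta'$ with $\beta,\beta'$ adjacent, it is negated by a reflection or by the longest element of a subsystem of type $A_3$. Hence the eigenspace is spanned by the elements $y-y^\vee$ with $y=(e^\beta-1)^2(e^{\beta'}-1)$. Every subsystem $A_2$ of $E_6$ lies in a subsystem $D_4$. So every weight in $\Z\beta+\Z\beta'$ is $W$-conjugate to its negative, and $\Tr_Q(y)=\Tr_Q(y^\vee)$.
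\end{proof}

\section{Spin and half-spin groups}\label{sec:Spin}

In this section, we eliminate the generator $M_s$ for large spin and half-spin groups and prove Theorem~\ref{thm:C}. The principle that a decomposition of a Brauer class produces extra cycles goes back to Karpenko's work on Severi--Brauer varieties \cite{Kar}.

\subsection{Cycles on gerbes}
Let $H$ be a group with a central involution $z$, and let $\overline H=H/\langle z\rangle$. An $\overline H$-torsor $E$ over a field $F$ gives a $\mu_2$-gerbe $\sG=[E/H]$, whose class $\beta(E)\in H^2(F,\Z/2)$ is the obstruction to lifting $E$ to $H$. Representations of $H$ and vector bundles on $\sG$ split into even and odd parts under $z$, compatibly with pull-back and push-forward (cf. \cite[\S~4]{KN}). We write $r(\rho)$ for the rank of the odd part of a virtual representation or bundle $\rho$.

For a $\mu_2$-gerbe $\sG$ of class $\beta$, consider those $\rho\in K_0(\sG)$ which, on the total space of some vector bundle over $\sG$, are combinations of coherent sheaves supported in codimension at least $4$. The integers $r(\rho)$ form an ideal $\mathfrak o(\beta)\subset\Z$ which depends only on $\beta$.

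\begin{lem}\label{lem:gerbe}
We have the following.
\begin{enumerate}
\item $r(F^4R(H))\subset\mathfrak o(\beta(E))$, with equality if $E$ is the generic fibre of $\overline U\to\overline U/\overline H$ for a good pair $(\overline V,\overline U)$ for $\overline H$.
\item $[F':F]\cdot\mathfrak o(\beta_{F'})\subset\mathfrak o(\beta)$ for every finite extension $F'/F$.
\end{enumerate}
\end{lem}
\begin{proof}
Vector bundles on $\sG$ form a semisimple category with one even and one odd simple object. So every bundle on $[E/H]$ is a direct summand of one coming from a representation of $H$, and every bundle on $\sG_{F'}$ is a direct summand of one coming from $\sG$. Since flat pull-back preserves the condition on supports, we may restrict ourselves to such bundles. The inclusion in (1) now follows by flat pull-back, and (2) follows by finite push-forward.

Suppose that $E$ is generic and let $V$ be a representation of $H$. An equivariant coherent sheaf on $E\times V$ extends to one on $\overline V\times V$ which is supported on the closure of the original support. Thus every class used to define $\mathfrak o(\beta(E))$ is the restriction of an element of $F^4R(H)$.
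\end{proof}

\begin{lem}\label{lem:five}
If $\beta\in H^2(F,\Z/2)$ is a sum of $m\ge5$ symbols, then $2^m\in\mathfrak o(\beta)$.
\end{lem}
\begin{proof}
By the theorem of Rost and Garibaldi \cite[Part~III]{Gar09}, the mod $2$ invariants of $\Spin_{12}$ over $\C$ have a basis in degrees $0,3,5,6$. Torsors under this group are split by extensions of $2$-power degree, so $\Inv^4(\Spin_{12})=0$. We also have $H^6(B\Spin_{12},\Z)=H^6(K(\Z,4),\Z)=0$. By Proposition~\ref{prop:BO}(2), all of $\CH^3(B\Spin_{12})$ is algebraically trivial. Being divisible and of finite exponent, this group is zero. Hence $F^3R(\Spin_{12})=F^4R(\Spin_{12})$.

The half-spin and vector representations $S$ and $V$ have Dynkin indices $8$ and $2$. Therefore $S-4V+16\in F^4R(\Spin_{12})$. We let $z$ generate the kernel of $\Spin_{12}\to\SO_{12}$, so that $r(S-4V+16)=32$. Every sum of five symbols is the Clifford invariant of a $12$-dimensional form of trivial discriminant. So Lemma~\ref{lem:gerbe}(1) settles the case $m=5$. In general, we split $m-5$ of the symbols by a multiquadratic extension and apply Lemma~\ref{lem:gerbe}(2).
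\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
By Proposition~\ref{prop:kernel}, we only need to show that $\gr^3R(G)=0$. By Corollary~\ref{cor:gen}, we may assume that $G=\Spin_{2m+1}$ with $m\ge5$, or $G=\HSpin_{4k}$ with $k\ge5$. Let $z$ generate the centre of $G$ and let $N=|Ws|$. Thus $N=2^m$ or $N=2^{2k-1}$. We claim that
\begin{equation}\label{eq:odd}
\text{there is }\rho\in F^4R(G)\text{ such that }r(\rho)\text{ is an odd multiple of }N.
\end{equation}

For $\Spin_{2m+1}$, the obstruction class of an $\SO_{2m+1}$-torsor is the class of its even Clifford algebra, which is a sum of $m$ symbols. So the claim follows from Lemmas~\ref{lem:gerbe} and~\ref{lem:five}.

For $\HSpin_{4k}$, let $\overline H$ be the image of the wreath product $\SO_4\wr S_k$ in $\PSO_{4k}$, and let $H$ be its inverse image in $G$. The weights $\frac12(\varepsilon_1,\varepsilon_1,\dots,\varepsilon_k,\varepsilon_k)$, with $\varepsilon_i=\pm1$, span an $H$-stable subspace $S_0\subset S$. It is the tensor product of the standard representations of the $k$ copies of $\SL_2$ attached to the roots $e_{2i-1}+e_{2i}$. The action of $\overline H$ on $\operatorname{End}(S_0)=M_2(\C)^{\otimes k}$ permutes the factors. Hence the twist of this algebra by an $\overline H$-torsor $E$ is the corestriction of a quaternion algebra from an \'etale algebra of degree $k$. Its class is $\beta(E)$, because $z$ acts on $S_0$ by $-1$.

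By the theorem of Rosset and Tate \cite{RT}, the corestriction of a symbol in degree $k$ is a sum of $k$ symbols. Lemmas~\ref{lem:gerbe} and~\ref{lem:five} therefore give $y\in F^4R(H)$ with $r(y)=2^k$. The group $H$ contains $N_Q$ for $Q=W(D_2)\wr S_k$, and
\[
[W:Q]=\frac{2^{2k-1}(2k)!}{4^k\,k!}=2^{k-1}\cdot1\cdot3\cdots(2k-1).
\]
By Proposition~\ref{prop:transfer}, $\rho=\Tr_Q(y)$ satisfies \eqref{eq:odd}.

We now conclude the proof. The group of sign changes in $W$ has order $N$ and acts freely on the weights which are odd under $z$. So $\varphi=r/N$ defines a homomorphism $I\to\Z/2$, with $\varphi(M_\alpha)=0$ and $\varphi(M_s)=1$. It kills $I^2$, since $r(xy)=-2r(x)r(y)$ for $x,y\in I$. If $\lambda$ is in the root lattice, then $P(\lambda,\mu)$ vanishes at both $1$ and $z$, so $r(P(\lambda,\mu))=0$. Thus $\varphi(\sR)=0$. Proposition~\ref{prop:gen}(2) and \eqref{eq:odd} now show that $\rho-M_s\in\sR+\Z M_\alpha$. Hence $I=2I+F^4R(G)+\Z M_\alpha$, and Corollary~\ref{cor:gen} applies. \qed

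\section{Ramification of invariants}\label{sec:Ram}

In this section, we collect the properties of unramified invariants that we need. We then treat $E_7^{\scon}$, $\HSpin_{12}$ and $\HSpin_{16}$, which are not covered by Theorem~\ref{thm:C}.

\subsection{Unramified invariants}
An invariant is called unramified if all its values have trivial residues at all discrete valuations trivial on $\C$. A class in $H^4_{\nr}(\C(V)^G,\Q/\Z)$ defines a section of $\sH^4(\Q/\Z)$ on a smooth compactification of $BG$. Every torsor over a field comes from a point of $BG$. So, by the valuative criterion of properness, $H^4_{\nr}(\C(V)^G,\Q/\Z)$ embeds into the group $\Inv^4_{\nr}(G)$ of unramified invariants.

\begin{lem}\label{lem:nr}
Let $a\in\Inv^4_{\nr}(G)$.
\begin{enumerate}
\item If $C\times Z\to G$ is a homomorphism with $Z$ finite abelian, then the value of $a$ on a $(C\times Z)$-torsor does not depend on its $Z$-component.
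\item Suppose that there is a $G$-torsor over a smooth rational variety $Y$ such that every $G$-torsor over a field is its fibre at a point of $Y$. Then $a=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Invariants commute with specialization by \cite[Part~1, \S~12]{GMS}. For (1), we may assume that $Z=\mu_n$. If $E$ is a $C$-torsor over $F$, then $a(E,(t))\in H^4(F(t))$ is unramified and hence comes from $H^4(F)$. So all its specializations agree. For (2), note that $a$ vanishes at the generic point of $Y$.
\end{proof}

The next lemma translates item (1) into a condition on representations.

\begin{lem}\label{lem:twist}
Let $a\in\Inv^4_{\nr}(G)$ and let $\rho\in F^3R(G)$ represent $\epsilon(a)$. Let $C\subset G$ be a connected semisimple subgroup with a central involution $y$, and let $\rho_-\in R(C)$ be the part of $\rho|_C$ which is odd under $y$. Then $c_2(\rho_-)\in2\CH^2(BC)$.
\end{lem}
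\begin{proof}
By Lemma~\ref{lem:nr}(1), the pull-backs of $a$ along the multiplication and the projection $C\times\langle y\rangle\to G$ agree. Let $t$ be the nontrivial character of $\langle y\rangle$. The naturality of $\epsilon$ gives $(t-1)\rho_-\in F^4R(C\times\mu_2)$.

The variety $X=BC\times(\mathbb A^4\setminus0)/\mu_2$ is a $\mathbb G_m$-bundle over $BC\times\mathbb P^3$. So its Chow ring is generated by $\CH^*(BC)$ and $c_1(t)$, and
\[
K_0(X)=K_0(BC)[t]/(t^2-1,(t-1)^4)=K_0(BC)\oplus(t-1)\cdot K_0(BC)/8.
\]
It follows that $F^4K_0(X)=\sum_j(t-1)^jF^{4-j}K_0(BC)$. Since $(t-1)^2=-2(t-1)$, we get $\rho_-\in F^3K_0(BC)+2K_0(BC)$. The map $c_2$ kills $F^3$, and it is additive because $\CH^1(BC)=0$.
\end{proof}

\subsection{The groups $E_7^{\scon}$ and $\HSpin_{12}$}

\begin{prop}\label{prop:small}
We have $\Inv^4_{\nr}(G)=0$ for $G=E_7^{\scon}$ and $G=\HSpin_{12}$.
\end{prop}
\begin{proof}
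In both cases, $\epsilon$ is injective by Propositions~\ref{prop:kernel} and~\ref{prop:top}. By Corollary~\ref{cor:gen}, it suffices to show that the generator $\rho$ of $\gr^3R(G)$ violates the conclusion of Lemma~\ref{lem:twist}.

For $E_7^{\scon}$, the representations $\ad$ and $V_{56}$ have Dynkin indices $36$ and $12$, so $\rho=\ad-3V_{56}+35$. We take $C=G$. Then $\rho_-=-3V_{56}$, while $c_2(V_{56})$ generates $\CH^2(BG)\otimes\Z_{(2)}$ by Proposition~\ref{prop:gen}.

For $\HSpin_{12}$, the representations $\ad$ and $S$ have indices $20$ and $8$, so $\rho=5S-2\,\ad-28$. Let $C$ be the image of $\Spin_8\times\Spin_4=\Spin_8\times\SL_2\times\SL_2$, and let $y$ be the element $-1$ of the first $\SL_2$.

Every irreducible representation $U\otimes U_1\otimes U_2$ of $C$ restricts to $\Spin_8$ with Dynkin index divisible by $4$. This is clear if $U_1$ or $U_2$ has even dimension, since all indices for $\Spin_8$ are even. Otherwise, the description of $\Lambda$ shows that $U$ is a representation of $\PSO_8$. We can then apply Proposition~\ref{prop:gen}(1), since the adjoint representation of $\PSO_8$ has index $12$.

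The conclusion of Lemma~\ref{lem:twist} would therefore force the index of $\rho_-$ on $\Spin_8$ to be divisible by $8$. But $\rho_-$ is congruent modulo $2R(C)$ to $S_8\otimes\C^2$, where $S_8$ is a half-spin representation of $\Spin_8$. So this index is $4$ modulo $8$.
\end{proof}

\subsection{The group $\HSpin_{16}$}
We let $F_0=\C(a,b,c,d)$ be a rational function field and put $\eta=(a,b,c,d)\in H^4(F_0,\Z/2)$. This class is ramified, and it equals $\gamma_2((a,b)+(c,d))$.

\begin{prop}\label{prop:16}
For $G=\HSpin_{16}$, the invariants $\gamma_2(A)$ and $e_4(S)$ form a basis of $\Inv^4(G)\cong(\Z/2)^2$, and $\Inv^4_{\nr}(G)=0$.
\end{prop}
\begin{proof}
We first show that $e_4(S)$ is defined. The group $\pi_1(G)$ is generated by the cocharacter $(\frac12,\dots,\frac12)$, whose positive weights on $S$ add up to $2+28$. As this is even, $G\to\SO_{128}$ lifts to $\Spin_{128}$. The representations $S$ and $\ad$ have Dynkin indices $32$ and $28$. So the generator of $H^4(B\Spin_{128},\Z)$ pulls back to $\pm4(c_2(S)-c_2(\ad))$, which is algebraic. By Proposition~\ref{prop:BO}(1), the Arason invariant of every twist of $S$ is zero. Hence these twists lie in the fourth power of the fundamental ideal of the Witt ring.

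By \eqref{eq:main}, Proposition~\ref{prop:top} and Corollary~\ref{cor:gen}, $\Inv^4(G)$ has order at most $4$. It suffices therefore to find two torsors over $F_0$ on which $(\gamma_2(A),e_4(S))$ takes the values $(\eta,\eta)$ and $(\eta,0)$.

Let $B=(\Z/4)^4$ be the Galois group of $F_0(\sqrt[4]a,\sqrt[4]b,\sqrt[4]c,\sqrt[4]d)$ over $F_0$. We view monomials in $a,b,c,d$ as homomorphisms $B\to\Z/2$. For a symbol $(x,y)$ in such monomials, we send each of the four standard generators $g$ of $B$ to $\mathbf i^{x(g)}\mathbf j^{y(g)}\in\SL_2$, where $\mathbf i,\mathbf j$ are quaternion units. We do this in the eight factors of $(\SL_2\times\SL_2)^4=\Spin_4^4$, using the symbols
\[
\begin{array}{llll}
Q_1=(a,b),&Q_2=(a,bc),&Q_3=(a,bd),&Q_4=(a,bcd),\\
Q_1'=(c,d),&Q_2'=(c,ad),&Q_3'=(ac,d),&Q_4'=(ac,ad).
\end{array}
\]
As alternating forms on $B$, they satisfy $\sum_iQ_i=0$ and $Q_i+Q_i'=(a,b)+(c,d)$.

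We have an orthogonal decomposition $S=\bigoplus_JS_J$ over the even subsets $J\subset\{1,2,3,4\}$. Here $S_J$ is the tensor product of the standard representations belonging to $Q_i$ for $i\notin J$ and to $Q_i'$ for $i\in J$. By the above relations, the images of the generators commute on each $S_J$. We thus get a homomorphism $B\to G$, and hence a $G$-torsor over $F_0$ with $[A]=(a,b)+(c,d)$.

In the factor belonging to $(x,y)$, the square of a lift of $g\in B$ is $(-1)^{f(g)}$, where $f=x+y+xy$ as a function $B\to\Z/2$. Let $f_i,f_i'$ be these functions for $Q_i,Q_i'$, and put $h_i=f_i+f_i'$. One computes that
\[
\textstyle\sum_if_i=0,\quad h_1+h_2=a+c,\quad h_1+h_3=a+d,\quad h_1+h_4=a+c+d.
\]
So $g^2$ acts on $S_J$ by the sign with exponent $\sum_{i\in J}h_i(g)$, and this function is nonzero for $J\ne\emptyset$. For such $J$, no character of $B$ in $S_J$ is self-dual, so the twist of $S_J$ is hyperbolic. On $S_\emptyset$, the group $B$ acts through $B/2B$, and the nontrivial elements of this quotient have trace zero. Hence $S_\emptyset$ is the regular representation of $B/2B$. Its twist is the Pfister form $\langle\!\langle a,b,c,d\rangle\!\rangle$. This gives the value $(\eta,\eta)$.

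For the second torsor, we take $Q_i=(a,b)$ and $Q_i'=(c,d)$ for all $i$. The six summands with $|J|=2$ are then isomorphic, and each of the other two is four times the regular representation of a quotient $(\Z/2)^2$. As $-1$ is a square, the twist of $S$ is hyperbolic. This gives the value $(\eta,0)$.
\end{proof}

\section{Proofs of the main results}\label{sec:End}

\subsection{Proof of Theorem~\ref{thm:B}}
Item (4) is Proposition~\ref{prop:16}. For the groups in Theorem~\ref{thm:C}, the sequence \eqref{eq:main} gives $\Inv^4(G)=\Inv^4_{\tp}(G)$. By Proposition~\ref{prop:top}, this group is zero for $G_2$, $F_4$, $E_7^{\ad}$, $E_8$, for $\Spin_{2m+1}$ with $m\ge5$, and for $\HSpin_{4k}$ with $k\ge5$ odd.

The $3$-primary part of $\Inv^4(E_6^{\ad})$ vanishes by \eqref{eq:main} and Propositions~\ref{prop:top} and~\ref{prop:E6}. An $E_6^{\ad}$-torsor lifts to $E_6^{\scon}$ over an extension of $3$-power degree, and every $E_6^{\scon}$-torsor comes from $F_4\times\mu_3$ (cf. \cite[\S~9]{Gar09}). So it reduces to $F_4$ over an extension of $3$-power degree. The prime-to-$3$ part of $\Inv^4(E_6^{\ad})$ therefore injects into $\Inv^4(F_4)=0$. This proves (1).

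For (2) and (3), we show that every nontrivial combination of the generators in Proposition~\ref{prop:top} takes the value $\eta$ on some torsor over $F_0$. Let $D=(a,b)\otimes(c,d)$. For $\PSp_{4k}$, we take $M_k(D)$ with a symplectic involution. The diagonal map $\PGL_2\times\PGL_2=\PSO_4\to\PSO_{4k}$ gives a torsor with $[A]=[D]$ and $[C_+]=k(a,b)$. On it, $\gamma_2(A)=\eta$ and $\gamma_2(C_+)=0$, and it lifts to $\HSpin_{4k}$ when $k$ is even. Finally, the sum of an Albert form of $D$ and a hyperbolic form gives a $\PSO_{4k}$-torsor with $[A]=0$ and $\gamma_2(C_+)=\eta$. \qed

\subsection{Proof of Theorem~\ref{thm:A}}
It suffices to show that $\Inv^4_{\nr}(G)=0$. Since $\eta$ is ramified, the preceding proof shows this for $E_6^{\ad}$ and for all groups in Theorem~\ref{thm:C}. The groups $E_7^{\scon}$, $\HSpin_{12}$ and $\HSpin_{16}$ were treated in \S~\ref{sec:Ram}. We go through the remaining groups.

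\textbf{Case 1:} $E_6^{\scon}$ and the other spin groups. For $E_6^{\scon}$, we apply Lemma~\ref{lem:nr}(1) to $F_4\times\mu_3$. The spaces $B\Spin_7$ and $B\Spin_9$ are retract rational (cf. \cite{Mer17}), and $\Spin_5=\Sp_4$ is special. Now let $Z$ be the centre of $\Spin_{2m}$, where $m\ge4$. Choosing an anisotropic line reduces any $\Spin_{2m}$-torsor to $Z\cdot\Spin_{2m-1}$. It then lifts to $Z\times\Spin_{2m-1}$, because $H^1(F,Z)\to H^1(F,Z/\mu_2)$ is surjective. By Lemma~\ref{lem:nr}(1), $\Inv^4_{\nr}(\Spin_{2m})$ injects into $\Inv^4_{\nr}(\Spin_{2m-1})=0$.

\textbf{Case 2:} $\Sp_{2n}$, $\SO_n$, $\HSpin_8\cong\SO_8$, and $\PSp_{2n}$ with $n$ odd. The first group is special. Torsors under the others are given by diagonal quadratic forms of determinant one, or by diagonal hermitian forms over a quaternion algebra. So Lemma~\ref{lem:nr}(2) applies, with $Y$ a torus.

\textbf{Case 3:} $\PSO_{2n}$ with $n\ge5$ odd. A torsor is given by a quaternion algebra $(a,b)$, a skew-hermitian form $\langle w_1,\dots,w_n\rangle$ whose entries are invertible pure quaternions, and a square root $u$ of its discriminant $\prod_i\Nrd(w_i)$ (cf. \cite{KMRT}). Let $Y$ be the smooth variety of these data. We use $w=w_1\cdots w_n$ as a coordinate in place of $w_2$. For fixed $w,w_3,\dots,w_n$, the purity of $w_2$ is one linear condition on $w_1$. So $Y$ is birational to the product of an affine space and the hypersurface $\Nrd(w)=u^2$. The latter is rational, since its equation is linear in $a$. Lemma~\ref{lem:nr}(2) now finishes the proof. \qed

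\end{document}
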